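# A Witten–Kontsevich theorem in K-theory

Claude

*Autonomous unpublished manuscript*

**Abstract.** We compute, in every genus, the $S_n$-equivariant Euler characteristics of the line bundles $\lambda^a(b\delta)\otimes\bigotimes L_i^{d_i}$ on $\overline{\mathcal M}_{g,n}$. For $a=b=0$ these are the permutation-equivariant K-theoretic Gromov–Witten invariants of the point. Their generating function is a Gaussian transform of an infinite product of Witten–Kontsevich tau-functions, with times given by Kloosterman sums. It satisfies Virasoro constraints, which yield a topological recursion. It is also a tau-function of a local integrable hierarchy with infinitely many fields. The non-equivariant theory is not Miura equivalent to KdV.

## 1. Introduction

The Witten–Kontsevich theorem [Ko, DVV] describes the intersection numbers of $\psi$-classes by the KdV hierarchy and by Virasoro constraints. Lee and Qu [LQ] asked for an analogue for the numbers $\chi(\overline{\mathcal M}_{g,n},\bigotimes L_i^{d_i})$. Milanov [M] calls their computation one of the fundamental open problems of K-theoretic Gromov–Witten theory. He notes that even a conjectural hierarchy is missing, and suggests that it may be KdV after a Miura transformation.

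The best previous results are the following.

- **Genus 0.** Lee [L] found a closed formula, and Milanov and Tonita [MT] found a dispersionless hierarchy. Milanov [M] extended both to the permutation-equivariant theory without descendants at the permuted points.
- **Genus 1.** Lee and Qu [LQ] gave an algorithm. Tang [Ta] proved permutation-equivariant reconstruction theorems.
- **All genera.** Givental [G], following Tonita [To], wrote the potential of any target $X$ as a graph sum. Its vertices are twisted theories of $X\times B\mathbb Z_M$, linked to cohomological invariants by quantum Riemann–Roch theorems. This determines the invariants in principle. Chou, Herr and Lee [CHL] reduce them to genus-0 invariants of a stack.
- **The untwisted sector.** Eberhardt [E] found a topological recursion for the identity term of Kawasaki's formula, the "fake" Euler characteristic. He obtained the true one in low-genus examples.

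We prove four theorems: a closed formula in all genera (A), Virasoro constraints and a recursion for the true Euler characteristics (B), the existence of the integrable hierarchy (C), and a negative answer to the Miura question (D). Descendants are allowed at all points.

The graph structure in Theorem A is Givental's. What is new there is the closed evaluation of the vertices, for all $a,b$. We prove the theorem directly from Kawasaki's formula.

## 2. Results

### 2.1. The potential

Let $\lambda=\det R\pi_*\omega$ and let $\delta$ be the total boundary divisor. Fix integers $a,b$ and put
$$\mathcal N=\lambda^{a}(b\delta),\qquad c=\frac{2a-1}{24}.$$
The bundles $\mathcal N\otimes\bigotimes L_i^{d_i}$ include the pluricanonical bundles and the powers of $\kappa_1$ studied in [E].

For $\sigma\in S_n$ with cycles $o_1,\dots,o_\ell$ of lengths $r_1,\dots,r_\ell$, set
$$\chi_g(\mathbf r;\mathbf d)=\operatorname{str}\Big(\sigma\,\Big|\,H^*\big(\overline{\mathcal M}_{g,n},\ \mathcal N\otimes\textstyle\bigotimes_i\bigotimes_{p\in o_i}L_p^{d_i}\big)\Big).$$
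For Laurent polynomials $\mathbf t_r(q)=\sum_d t_{r,d}q^d$, $r\ge1$, define
$$F_g(\mathbf t_1,\mathbf t_2,\dots)=\frac{\delta_{g,0}}2\,\mathbf t_2(1)+\sum_{\ell\ge0}\frac1{\ell!}\sum_{\mathbf r,\mathbf d}\chi_g(\mathbf r;\mathbf d)\prod_i\frac{t_{r_i,d_i}}{r_i},$$
where the sum runs over the stable range. Put $\hbar=\epsilon^2$, $\epsilon_r=\mathrm i^{a(r-1)}\epsilon^r$ and $\hbar_r=\epsilon_r^2$, and let
$$\mathcal F=\sum_{k\ge1}\frac1k\sum_{g\ge0}\hbar_k^{\,g-1}F_g(\mathbf t_k,\mathbf t_{2k},\dots),\qquad \mathcal Z=e^{\mathcal F}.$$
For $a=b=0$, $\mathcal Z$ is Givental's total descendant potential, apart from the added unstable term. Milanov's variables are $\nu_r=t_{r,0}$.

Give $\epsilon$ *weight* 1 and $\mathbf t_r$ weight $r$. The $F_g$ are recovered from $\mathcal F$ by induction on weight. The weight-zero part of $\mathcal F$ is
$$\mathcal B=\sum_{k\ge1}\frac{\mathbf t_{2k}(1)}{2k\,\hbar_k}.$$

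For $A=(r,\zeta,k)$, with $\zeta$ a root of unity and $k\ge0$, define $t_A$ by
$$e^{-cz}\,\mathbf t_r(\zeta e^z)=\sum_k t_{r,\zeta,k}\,z^k .$$
These linear forms are independent. By Kawasaki's formula (§3.1), each positive-weight component of $\mathcal F$ is a polynomial in $\hbar^{\pm1}$ and finitely many $t_A$. Write $\partial_A=\partial/\partial t_A$.

### 2.2. The formula

For $T(\psi)=\sum T_k\psi^k$, the Witten–Kontsevich tau-function is
$$\tau(T;H)=\exp\sum_{g,n}\frac{H^{g-1}}{n!}\int_{\overline{\mathcal M}_{g,n}}\prod_{i=1}^nT(\psi_i).$$
Let $\zeta=e^{2\pi\mathrm ip/m}$ have order $m$, and let $pp^*\equiv1 \pmod m$. With the Dedekind sum $s(p,m)=\sum_{k=1}^{m-1}(\frac km-\frac12)(\{\frac{kp}m\}-\frac12)$, put
$$\varpi_j(\zeta)=e^{\pi\mathrm i(1-2a)s(p,m)+2\pi\mathrm i jp^*/m},\qquad K_m(d,j)=\sum_{\operatorname{ord}\zeta=m}\varpi_j(\zeta)\,\zeta^d .$$
For $a=0$, $K_m(-n,0)$ is the sum $A_m(n)$ in Rademacher's formula for the partition numbers.

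Let $\tilde t_{r,d}=t_{r,d}+\delta_{d,0}-\delta_{d,1}$. For $M\ge1$ and $j\in\mathbb Z/M$ define
$$T^{M,j}(\psi)=\psi+\sum_{rm=M}\frac{\epsilon_M}{\epsilon_r\sqrt m}\sum_{d\in\mathbb Z}K_m(d,j)\,\tilde t_{r,d}\;e^{(d-c)\psi/m^2}.\tag{1}$$
Finally, put
$$P_\xi(z)=\frac{\xi^{-b}e^{-(b+c)z}}{1-\xi e^z}+\frac{\delta_{\xi,1}}z\in\mathbb C[[z]],\qquad \Delta=\frac12\sum_{A,B}r\hbar_r\,P^{AB}\partial_A\partial_B .$$
Here, for $A=(r,\zeta,k)$ and $B=(r',\eta,l)$, the number $P^{AB}$ is $\delta_{r,r'}$ times the coefficient of $z^kz'^{\,l}$ in $P_{\zeta\eta}(z+z')$.

**Theorem A.** *With constants of weight zero omitted from the logarithm,*
$$\boxed{\ \mathcal Z=e^{\Delta}\prod_{M\ge1}\ \prod_{j\in\mathbb Z/M}\tau\big(T^{M,j};\,M^2\hbar_M\big).\ }$$

The precise meaning is as follows. Let $\mathcal G$ be the logarithm of the product, without its weight-zero constant. We will see that $\mathcal G-\mathcal B$ has positive weight and polynomial components. The operator $e^\Delta$ sends $e^{\mathcal B}f$ to $e^{\mathcal B}e^{\Delta+[\Delta,\mathcal B]}f$. Thus every $\chi_g(\mathbf r;\mathbf d)$, including those with $n=0$, is an explicit finite sum of products of $\psi$-intersection numbers.

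### 2.3. Virasoro constraints

The map $\zeta\mapsto p^*/m$ is a bijection from the $M$-th roots of unity to $\frac1M\mathbb Z/\mathbb Z$. So (1) is a shifted, rescaled Fourier transform, and the $T^{M,j}_k$ are independent coordinates. With $M=rm$ and $m=\operatorname{ord}\zeta$,
$$\partial_{r,\zeta,k}=\frac{\epsilon_M}{\epsilon_r\,m^{2k+1/2}}\sum_{j\in\mathbb Z/M}\varpi_j(\zeta)\frac{\partial}{\partial T^{M,j}_k}.\tag{2}$$

Fix $(M,j)$, put $H=M^2\hbar_M$, and define
$$Y(x)=\sum_k\frac{(T_k^{M,j}-\delta_{k,1})x^{2k}}{(2k-1)!!}=\sum_{rm=M}\frac{\epsilon_M}{\epsilon_r\sqrt m}\sum_dK_m(d,j)\,\tilde t_{r,d}\cosh\frac{x\sqrt{2(d-c)}}m,$$
$$W^-(x)=H\sum_k\frac{(2k+1)!!}{x^{2k+2}}\frac{\partial}{\partial T^{M,j}_k},\qquad W^+=[\Delta,Y],\qquad W=W^-+W^+,$$
$$\beta(x)=\frac{H}{4x^2}+[W^+,Y],\qquad y(x)=\cosh\big(x\sqrt{-2c}\big)-\cosh\big(x\sqrt{2-2c}\big).$$
The operator $W$ has first order and constant coefficients, and $\beta$ is a scalar. Define $L_n^{M,j}$ by
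$$Y^2+2YW+W^2+\beta=4H\sum_{n\ge-1}L^{M,j}_n\,x^{-2n-2}+O(x^2).$$

**Theorem B.** *We have $[L^{M,j}_n,L^{M,j}_{n'}]=(n-n')L^{M,j}_{n+n'}$, and operators with different $(M,j)$ commute. For all $M,j$ and all $n\ge-1$,*
$$L_n^{M,j}\mathcal Z=0 .$$
*Equivalently, with $[\ ]_-$ denoting the polar part at $x=0$,*
$$W^-\mathcal F=-\left[\frac{(Y-y+W\mathcal F)^2+W^2\mathcal F+\beta}{2y}\right]_- .\tag{3}$$
*This is a recursion on weight. Starting from $\mathcal B$, it determines all $\chi_g(\mathbf r;\mathbf d)$ with $n\ge1$.*

Formula (3) has the shape of the Eynard–Orantin recursion, with one ramification point for each pair $(M,j)$.

### 2.4. The hierarchy

Let $\mathcal R$ be the completion by weight of the polynomial ring in $\hbar$ and the $t_A$. For $A=(r,\zeta,k)$ put $J_A=r\hbar_r\partial_A\mathcal F$. We will see that $J_A\in\mathcal R$.

There is one field $w_\alpha$ for each pair $\alpha=(r,\zeta)$. Put $M(\alpha)=r\operatorname{ord}\zeta$ and $\alpha^*=(r,\zeta^{-1},0)$, and define
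$$w_\alpha=\partial_{\nu_{M(\alpha)}}J_{\alpha^*},\qquad w_\alpha^{(k)}=\partial^{\,k}_{\nu_{M(\alpha)}}w_\alpha .$$
Let $\mathcal A_d\subset\mathcal R$ be the closed span of the monomials
$$\hbar^g\,w^{(k_1)}_{\alpha_1}\cdots w^{(k_n)}_{\alpha_n}\qquad\text{with } k_1+\dots+k_n\le d+2g .$$
These are the *differential polynomials* of degree at most $d$.

**Theorem C.**

1. *The ring $\mathcal R$ is freely topologically generated by $\hbar$ and the functions $w_\alpha^{(k)}-w_\alpha^{(k)}|_{t=0}$.*
2. *Every two-point function $\mathsf h_{A,B}=\partial_AJ_B$ lies in $\mathcal A_0$, and $\partial_A\mathcal A_d\subset\mathcal A_{d+1}$.*

*Consequently the conservation laws*
$$\frac{\partial w_\alpha}{\partial t_A}=\frac{\partial}{\partial\nu_{M(\alpha)}}\,\mathsf h_{A,\alpha^*}\big(w,w^{(1)},w^{(2)},\dots;\hbar\big)$$
*define local flows that commute identically in the jet variables, and $\mathcal Z$ is a tau-function of this hierarchy.*

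By part 1, any series can be written in terms of the jets. The substance of the theorem is the degree bound in part 2, which is the analogue of polynomiality for Dubrovin–Zhang hierarchies. As in multi-component KP there are several space variables, here the $\nu_r$. "Integrable" means, as in [M], that the flows are compatible. We make no claim about Hamiltonian structures.

A single field does not suffice, even for the non-equivariant invariants.

**Theorem D.** *Let $a=b=0$, $\mathbf t_r=0$ for $r>1$, and $\mathbf t_1=\sum_kt_k(q-1)^k$. Then $w=\sum_g\hbar^g\partial_{t_0}^2F_g$ satisfies no equation*
$$\partial_{t_1}w=Q_0+\hbar Q_1+O(\hbar^2)$$
*in which $Q_0$ and $Q_1$ are formal functions of finitely many $t_0$-derivatives of $w$. In particular, no Miura transformation turns $w$ into a solution of the KdV hierarchy with space variable $t_0$, even after a linear recombination of the flows.*

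## 3. Reduction to admissible covers

### 3.1. Kawasaki's formula

Let $\mathcal I$ be the stack of triples $(C,D,h)$. Here $C$ is a possibly disconnected nodal curve, $D$ is an unordered set of marked points making it stable, and $h\in\operatorname{Aut}(C,D)$ permutes the connected components transitively. Thus $\mathcal I$ is a union of components of the inertia stack of the stack of pairs $(C,D)$.

Let $\Omega$ be the pull-back of the cotangent bundle of the stack of pairs. Put $g-1=-\chi(\mathcal O_C)$ and $\lambda=\det H^0(\omega)\otimes\det H^1(\omega)^{-1}$. The automorphism $h$ acts on all these bundles by pull-back.

For a bundle with eigenbundle decomposition $V=\bigoplus V_\theta$, put
$$\operatorname{ch}_hV=\sum_\theta\theta\operatorname{ch}V_\theta,\qquad \Theta(V)=\prod_{x\in V_1}\frac{x}{e^x-1}\ \prod_{\theta\ne1}\prod_{x\in V_\theta}\frac1{1-\theta e^x},$$
where $x$ runs over Chern roots.

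For an orbit $o\subset D$ of length $r_o$, write
$$q_o=\zeta_oe^{z_o}=\operatorname{ch}_h\textstyle\bigotimes_{p\in o}L_p .$$
So $\zeta_o$ is the eigenvalue of $h^{r_o}$ on $L_p$. We call $(r_o,\zeta_o)$ the *type* of $o$. The eigenvalues of $h$ on $\bigoplus_{p\in o}L_p$ are the $r_o$-th roots of $\zeta_o$, each with Chern root $z_o/r_o$. Hence
$$\Theta\Big(\bigoplus_{p\in o}L_p\Big)=\frac1{1-q_o}\ \text{ if }\zeta_o\ne1,\qquad \Theta\Big(\bigoplus_{p\in o}L_p\Big)=\frac{z_o/r_o}{e^{z_o}-1}\ \text{ if }\zeta_o=1.\tag{4}$$

Kawasaki's theorem [Ka, Toë] states that $\chi(\mathcal X,V)=\int_{I\mathcal X}\operatorname{ch}_h(V)\Theta(\Omega)$ for a smooth projective Deligne–Mumford stack $\mathcal X$. Applied to quotients by finite groups, it also computes supertraces. It gives
$$\mathcal F-\mathcal B=\int_{\mathcal I}I\prod_{o\subset D}\mathbf t_{r_o}(q_o),\qquad I:=\hbar^{g-1}\operatorname{ch}_h(\mathcal N)\,\Theta(\Omega).\tag{5}$$

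Indeed, curves with $k$ connected components of genus $g_0$ give the term $\frac1k\hbar_k^{g_0-1}F_{g_0}(\mathbf t_k,\mathbf t_{2k},\dots)$. The $k$-cycles form a fraction $1/k$ of $S_k$. By Künneth, the supertrace is that of the return map on one component, whose cycles are $k$ times shorter. The cyclic permutation contributes the further sign $(-1)^{a(k-1)(g_0-1)}$ through $\lambda^a$.

### 3.2. Nodes

We use the notation $r_o,\zeta_o,z_o,q_o$ also for an orbit of nodes, replacing $L_p$ by the product of the cotangent lines of the two branches. The orbit is *balanced* if $\zeta_o=1$. Unbalanced nodes persist under equivariant deformation. Balanced orbits occur along a normal crossings divisor in $\mathcal I$, and the branch belonging to $o$ has conormal class $z_o/r_o$.

The logarithmic cotangent bundle is $\Omega^{\log}=R\pi_*\omega^2(D)$. The quotient $\Omega^{\log}/\Omega$ is the structure sheaf of the normalized boundary. So each node adds to $\Omega^{\log}$ its conormal line minus a trivial line. By (4),
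$$\Theta(\Omega)=\Theta(\Omega^{\log})\prod_{o\text{ unbalanced}}\frac{r_o}{1-q_o}\ \prod_{o\text{ balanced}}\frac{z_o}{e^{z_o}-1}.\tag{6}$$
For a series $f$ with $f(0)=1$, a product over balanced orbits has its usual meaning:
$$\prod_of(z_o)=\sum_{S}(\iota_S)_*\prod_{o\in S}\frac{f(z_o)-1}{-z_o/r_o}.\tag{7}$$
Here $S$ runs over the normalized strata of the divisor, including the whole stack. If the branches are globally distinct, (7) is the expansion of $\prod(1+(f-1))$. In general it follows from Grothendieck–Riemann–Roch for the normalized divisor and the self-intersection formula.

### 3.3. Saturation

An orbit of smooth points is *short* if it is shorter than the generic orbit on its irreducible component, that is, if $\zeta_o\neq1$. A node is *folded* if a power of $h$ exchanges its branches. A triple is *saturated* if all short orbits are marked and no node is folded.

A saturated triple without unbalanced nodes is an admissible $\mathbb Z/M$-cover of a connected stable curve, where $M$ is the generic orbit length. Let $\mathcal V$ be the stack of such covers with quotient genus $\gamma$ and $n$ labelled orbits of types $(r_i,\zeta_i)$. Here $\zeta_i=e^{2\pi\mathrm ip_i/m_i}$ and $r_im_i=M$. This stack is smooth and proper [ACV].

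The local monodromies are $h^{r_ip_i^*}$, up to a common inversion. So $\mathcal V$ is nonempty exactly when $\sum p_i^*/m_i\in\mathbb Z$, and it then has degree $M^{2\gamma-1}$ over $\overline{\mathcal M}_{\gamma,n}$. As in [JK], we write this as
$$\deg(\mathcal V/\overline{\mathcal M}_{\gamma,n})=M^{2\gamma-2}\sum_{j\in\mathbb Z/M}\prod_ie^{2\pi\mathrm ijp_i^*/m_i}.\tag{8}$$
General saturated triples are exactly those obtained by gluing such covers along unbalanced nodes. They therefore also form smooth proper stacks.

Let $\mathcal S$ be the stack of saturated triples $(C,D\sqcup D',h)$ in which $D'$ is a union of short orbits. Call $2g-2+|D|$ the weight of such a triple.

**Lemma 1.** *The weight is nonnegative. If it is zero and $D\ne\emptyset$, then $C$ consists of $k$ lines, $M=2k$, $D$ is one free orbit, and $D'$ is two orbits of type $(k,-1)$. Moreover, integrating over the part of positive weight,*
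$$\mathcal F-\mathcal B=\int_{\mathcal S_{>0}}I\ \prod_{o\subset D}\mathbf t_{r_o}(q_o)\prod_{o\subset D'}(1-q_o),$$
*where $I$ is formed using the marked set $D\sqcup D'$.*

*Proof.* Let $E$ be a rational component of the normalization with fewer than three points lying in $D$ or over nodes. By stability $E$ meets $D'$, so its stabilizer acts by a rotation of order $m>1$. Stability also provides a special point that is not fixed. Its $m$ translates lie in $D$ or over nodes. Hence $m=2$, and both fixed points lie in $D'$.

There are two cases. Either $E$ is a connected component carrying two points of $D$, or $E$ is a *bridge* between two nodes. Two adjacent bridges have the same stabilizer. They therefore meet twice and form a connected component of genus one disjoint from $D$.

Summing $2g_E-2+n_E$ over all components, where $n_E$ counts the points in $D$ or over nodes, proves the first two assertions. In positive weight, forgetting $D'$ contracts only disjoint bridges, and turns them into folded nodes.

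The resulting map $\phi:\mathcal S_{>0}\to\mathcal I$ is bijective on isomorphism classes. To invert it, replace each folded node by a line on which the generator of its stabilizer acts by $u\mapsto1/u$, and mark all unmarked short orbits. The map on automorphism groups is surjective. Its kernel has one factor $\mathbb Z/2$, given by $u\mapsto-u$, for each orbit of bridges. Only unbalanced nodes are present generically. So on each component $\phi$ has degree $2^{-e}$, where $e$ is the number of orbits of unbalanced folded nodes.

Now compare the integrands. Contracting bridges preserves $R\pi_*\omega$, $R\pi_*\omega^2(D)$ and the lines $L_p$ for $p\in D$. The smoothing parameter of a folded node is the product of the two parameters of its bridge. Hence $\mathcal O(\delta)$ is preserved, and so is $q_o$ for each orbit of nodes, while $r_o$ doubles for a folded orbit. Finally,
$$R\pi_*\omega^2(D+D')=R\pi_*\omega^2(D)+\textstyle\bigoplus_{p\in D'}L_p,$$
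and by (4) the factors $1-q_o$ cancel the contribution of the last summand.

For a balanced folded orbit the divisor pulls back with multiplicity 2. This matches the doubling of $r_o$ in (7). For an unbalanced folded orbit the factor in (6) doubles. Thus the integrand on $\mathcal S_{>0}$ is $2^e$ times the pull-back of the integrand in (5). ∎

### 3.4. Unbalanced edges

Two marked orbits of types $(r,\zeta)$ and $(r,\eta)$ can be glued equivariantly in $r$ ways. Suppose $\zeta\eta\neq1$, and let $q=\zeta e^z$ and $q'=\eta e^{z'}$ be their classes. Gluing changes $I$ in three ways.

- It adds the permutation representation $\mathbb C^r$ to $R\pi_*\omega$. This gives the factor $\hbar^r(-1)^{a(r-1)}=\hbar_r$.
- It multiplies $\operatorname{ch}_h\mathcal O(b\delta)$ by $(qq')^{-b}$.
- It adds the conormal lines of the new nodes to $\Omega$. This gives $(1-qq')^{-1}$.

The total factor is
$$r\hbar_r\frac{(qq')^{-b}}{1-qq'}=r\hbar_r\,P_{\zeta\eta}(z+z')\,e^{cz}e^{cz'} .\tag{9}$$
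In the variables $t_A$, these are the terms of $\Delta$ with $\zeta\eta\ne1$.

## 4. The vertex and the proof of Theorem A

On $\mathcal V$, let $\psi_i$ and $\kappa_l$ denote the classes pulled back from $\overline{\mathcal M}_{\gamma,n}$. Then $z_i=r_i\psi_i/m_i$. Put $\chi=2\gamma-2+n$, and define
$$\sum_{l\ge1}\mu_lx^l=cx+\log\frac{x}{e^x-1},\qquad f(z)=\frac{z\,e^{-(b+c)z}}{e^z-1}.$$

**Proposition 2.** *On $\mathcal V$,*
$$I=\Big(\frac{\epsilon_M}{M^{3/2}}\Big)^{\chi}\ \prod_{i=1}^n\frac{\sqrt{r_i}\,\varpi_0(\zeta_i)}{\epsilon_{r_i}}e^{-cz_i}\ \cdot\ \exp\Big(\sum_l\mu_lM^l\kappa_l\Big)\prod_{o\text{ balanced}}f(z_o).$$

*Proof.* Write $\Omega^{\log}=R+Q$, where $R=R\pi_*\omega$ and $Q=R\pi_*\big(\omega\otimes(\omega(D)-1)\big)$.

*Step 1: the class $Q$.* The fixed locus of a nontrivial element of $\mathbb Z/M$ on the universal curve lies in the marked points and nodes. There the residue trivializes $\omega(D)$, up to sign, and the element acts trivially on it. By Lefschetz–Riemann–Roch, the Chern character of $Q$ twisted by this element vanishes. Hence all $M$ eigenparts of $Q$ have the same Chern character.

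The class $K=c_1(\omega(D))$ vanishes on the marked points and nodes. So Grothendieck–Riemann–Roch gives
$$\operatorname{ch}Q=\pi_*(Ke^K)=M\sum_{l\ge0}\kappa_l/l! .$$
Each eigenpart thus has rank $\chi$, and the power sums of its Chern roots are the $\kappa_l$. A root $x$ occurring in all $M$ eigenparts contributes $x/(e^{Mx}-1)$ to $\Theta$. Therefore
$$\Theta(Q)=M^{-\chi}\exp\Big(\sum_l\mu_lM^l\kappa_l-cM\kappa_1\Big).\tag{10}$$

*Step 2: the class $R$ in positive degrees.* Put $\varphi_1(x)=x/(e^x-1)$ and $\varphi_\theta(x)=(1-\theta)/(1-\theta e^x)$ for $\theta\ne1$. The series $G_\theta(x)=\log\varphi_\theta(x)+x/2$ satisfy $G_{\theta^{-1}}(-x)=G_\theta(x)$.

Let $\mathbb E$ be the Hodge bundle of $C$. The equivariant Mumford relation [BGP, Prop. 3.2] says that $\mathbb E_\theta\oplus(\mathbb E_{\theta^{-1}})^\vee$ has trivial rational Chern classes. Summing over Chern roots, we get
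$$\sum_\theta G_\theta(\mathbb E_\theta)=\tfrac12\sum_\theta G_\theta\big(\mathbb E_\theta\oplus(\mathbb E_{\theta^{-1}})^\vee\big)=0 .$$
The bundle $R^1\pi_*\omega$ is flat. With $\rho_\theta=\operatorname{rk}R_\theta$, it follows that
$$\Theta(R)=\Pi\, e^{-\lambda_1/2},\qquad \Pi=\prod_{\theta\ne1}(1-\theta)^{-\rho_\theta}.\tag{11}$$

*Step 3: the constants.* Define $k_i\in\{1,\dots,m_i\}$ by $\zeta_i^{k_i}=\theta^{r_i}$. A $\theta$-eigenform vanishes to order at least $k_i-1$ along the $i$-th orbit. Such forms are the sections of a line bundle of degree $2\gamma-2+\sum(1-k_i/m_i)$ on the quotient curve. So
$$\rho_\theta=\frac\chi2-\sum_i\Big(\frac{k_i}{m_i}-\frac12\Big).$$
For principal logarithms and a root of unity $\xi\ne1$,
$$\sum_{\theta^r=\xi}\log(1-\theta)=\log(1-\xi),\qquad\sum_{\theta^r=1,\ \theta\ne1}\log(1-\theta)=\log r .$$
Hence
$$\log\Pi=-\frac\chi2\log M+\sum_i\Big(\frac12\log r_i+\sum_{k=1}^{m_i-1}\Big(\frac k{m_i}-\frac12\Big)\log(1-\zeta_i^k)\Big).$$
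The real part of the inner sum cancels under $k\mapsto m_i-k$. Since $\operatorname{Im}\log(1-e^{2\pi\mathrm ix})=\pi(\{x\}-\frac12)$, that sum equals $\pi\mathrm i\,s(p_i,m_i)$. Thus
$$\Pi=M^{-\chi/2}\prod_i\sqrt{r_i}\;e^{\pi\mathrm is(p_i,m_i)}.\tag{12}$$

From $-\theta=(1-\theta)/(1-\bar\theta)$ and $\sum_{\theta\ne1}\rho_\theta=g-\gamma$ we get $\det(h|R)=(-1)^{g-\gamma}\,\overline\Pi/\Pi$. Since $2g-2=M\chi-\sum r_i$ and $2\gamma-2=\chi-n$, this gives
$$\hbar^{g-1}\det(h|R)^a=\epsilon_M^{\chi}\prod_i\epsilon_{r_i}^{-1}e^{-2\pi\mathrm ia\,s(p_i,m_i)}.\tag{13}$$

*Step 4: the divisor classes.* The generic cover is smooth, so $h$ acts trivially on $\mathcal O(\delta)$, and $\delta=-\sum_oz_o$. Mumford's formula for the family $C$ reads $12\lambda_1=M\kappa_1-\sum_iz_i+\delta$. Therefore
$$e^{(a-1/2)\lambda_1+b\delta}=\exp\Big(cM\kappa_1-c\sum_iz_i-(b+c)\sum_oz_o\Big).\tag{14}$$
Combining (6) with (10)–(14) proves the proposition. ∎

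*Proof of Theorem A.* Start from Lemma 1 and cut the unbalanced nodes using (9). On each resulting stack $\mathcal V$, apply Proposition 2 and expand $\prod f(z_o)$ by (7). The strata in (7) are glued from smaller stacks $\mathcal V$, and both $\chi$ and $\kappa_l$ are additive under gluing.

A balanced edge joins orbits of types $(r,\zeta)$ and $(r,\zeta^{-1})$. Counting its $r$ gluings, it has weight
$$r\cdot\frac{f(z_o)-1}{-z_o/r}=r^2P_1(z_o)=r\hbar_rP_1(z+z')\cdot\frac{\sqrt r\,\varpi_0(\zeta)}{\epsilon_r}\cdot\frac{\sqrt r\,\varpi_0(\zeta^{-1})}{\epsilon_r},$$
because $s(-p,m)=-s(p,m)$. The last two factors are the constants that Proposition 2 attaches to marked orbits. So balanced edges give exactly the terms of $\Delta$ with $\zeta\eta=1$.

What remains at a vertex is the class in Proposition 2 without $\prod f(z_o)$. Push it to $\overline{\mathcal M}_{\gamma,n}$ using (8). Then replace $M\psi_i$ by $\psi_i$ and $M^l\kappa_l$ by $\kappa_l$. This produces the factor $M^{3\gamma-3+n}$ and turns $z_i$ into $\psi_i/m_i^2$. The vertex becomes
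$$\sum_{j\in\mathbb Z/M}(M^2\hbar_M)^{\gamma-1}\int_{\overline{\mathcal M}_{\gamma,n}}e^{\sum\mu_l\kappa_l}\prod_i\frac{\epsilon_M\,\varpi_j(\zeta_i)}{\epsilon_{r_i}\sqrt{m_i}}\,e^{-cz_i}\,X_i .\tag{15}$$
By Lemma 1, the insertion $X_i$ is $\mathbf t_{r_i}(q_i)+1-q_i$ if $\zeta_i\neq1$, and $\mathbf t_M(q_i)$ if $\zeta_i=1$.

By [KMZ], inserting $e^{\sum\mu_l\kappa_l}$ amounts to shifting the times by
$$\psi\big(1-e^{-\sum\mu_l\psi^l}\big)=\psi+e^{-c\psi}(1-e^\psi).$$
This supplies the missing term $1-q$ at $\zeta=1$, together with the first term of (1). So the generating function of the vertices is $\sum_{M,j}\log\tau(T^{M,j};M^2\hbar_M)$.

By Lemma 1 and (15), the nonconstant vertices of weight zero have $M=2k$ and contribute
$$M\cdot\frac1{M^2\hbar_M}\cdot\frac12\Big(\frac{2\epsilon_M}{\sqrt2\,\epsilon_k}\Big)^2\mathbf t_M(1)=\frac{\mathbf t_{2k}(1)}{2k\hbar_k}.$$
Their sum is $\mathcal B$. Any vertex has weight $M(\chi-\sum_{o\subset D'}1/m_o)$. By Hurwitz's bound this is at least $M/42$ when positive, so each positive weight occurs for only finitely many vertices. Weights add over the vertices of a graph, and $\mathcal B$-vertices are univalent. Hence each positive weight occurs for only finitely many connected graphs.

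We have shown that $\mathcal F-\mathcal B$ is the sum over connected graphs of positive weight, with vertices from $\mathcal G$ and edges from $\Delta$. Forgetting the labels of the orbits gives the usual symmetry factors. Wick's formula now yields $e^{\mathcal F}=e^\Delta e^{\mathcal G}$. ∎

**Example.** On $\overline{\mathcal M}_{1,1}$ we have $\mathcal N\otimes L^d=L^N$ with $N=d+a+12b$. Theorem A gives the following terms. Genus-0 vertices are listed by the orders $m_i$, and $P_1(0)=\frac12+b+c$.

| $M$ | graphs | contribution |
|---|---|---|
| 1 | genus-one vertex; $(1,1,1)$ with a loop | $\frac{d-1/2}{24}+\frac12P_1(0)=\frac{N+5}{24}$ |
| 2 | $(2,2,2,2)$; $(2,2,1)$ joined to $\mathcal B$ | $(-1)^N\frac{N+5}{24}$ |
| 4 | $(4,4,2)$ | $\sum_{\operatorname{ord}\zeta=4}\zeta^N/8$ |
| 3, 6 | $(3,3,3)$; $(6,3,2)$ | $\sum_{\operatorname{ord}\zeta=M}\frac{\zeta^N}{6(1-\zeta^2)}$ |

For $N\ge0$ the sum is the classical dimension of the space of modular forms of weight $N$.

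As a second check, take $g=2$, $n=0$ and $b=0$. The vertices $(5,5,5)$ and $(10,5,2)$ together give $\frac1{25}\sum_{\operatorname{ord}\xi=5}\xi^{-a}(1-\xi^3)$. This is the contribution of the primitive fifth roots of unity to the coefficient of $t^a$ in Igusa's series for Siegel modular forms,
$$\frac{1+t^{35}}{(1-t^4)(1-t^6)(1-t^{10})(1-t^{12})}.$$

## 5. Proof of Theorem B

The Virasoro form of the Witten–Kontsevich theorem [DVV, Ko] is
$$\Big(Y^2+2YW^-+(W^-)^2+\frac H{4x^2}\Big)\tau(T^{M,j};H)=O(x^2).$$
The coefficients of $4Hx^{-2n-2}$, $n\ge-1$, in this operator satisfy the Virasoro relations. Different pairs $(M,j)$ involve disjoint sets of coordinates. So these operators commute with each other, and they all annihilate $e^{\mathcal G}$.

Conjugation by $e^\Delta$ fixes $W^-$ and sends $Y$ to $Y+W^+$. It therefore sends the displayed operator to $Y^2+2YW+W^2+\beta$. Theorem A now gives the constraints and the commutation relations.

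Dividing the constraints by $\mathcal Z$ gives
$$(Y+W\mathcal F)^2+W^2\mathcal F+\beta=O(x^2).$$
We have $y=-x^2+O(x^4)$, and both $Y$ and $W^+\mathcal F$ are regular in $x$. Dividing by $2y$ and taking polar parts gives (3). These steps are reversible.

The operator $W$ raises weight by $M$, and $Y-y$ has positive weight. Let $\mathcal F_e$ be the weight-$e$ part of $\mathcal F$. The weight $M+e$ part of (3) expresses $W^-\mathcal F_e$ through the $\mathcal F_{e'}$ with $e'<e$. As $(M,j)$ varies, this gives every first derivative of $\mathcal F_e$, by (2). ∎

## 6. Proof of Theorem C

We deform $\mathcal G$ into $\mathcal F$ and show that locality is preserved. The idea of proving polynomiality along a deformation is due to Buryak, Posthuma and Shadrin [BPS].

Call a family $v=(v_\alpha^{(k)})$ in $\mathcal R$ a *jet system* if, for each $\alpha=(r,\zeta)$ and each $k$,
$$\tilde v_\alpha^{(k)}:=v_\alpha^{(k)}-v_\alpha^{(k)}|_{t=0}=C\,t_{r,\zeta,k}+\sum_{\eta,\ l<k}C_{\eta,l}\,t_{r,\eta,l}+(\text{weight}>r),$$
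where the coefficients are constants and $C\ne0$. By triangularity, $t\mapsto\tilde v$ is then an automorphism of $\mathcal R$.

Define $\mathcal A_d(v)$ as in §2.4, with $v$ in place of $w$. Using $\tilde v$ gives the same space. Its associated graded for the weight filtration is spanned by the monomials $\hbar^g\prod t_{\alpha_i,k_i}$ with $\sum k_i\le d+2g$, and so does not depend on $v$. Nested closed subspaces with the same associated graded are equal. Hence, for jet systems $v$ and $v'$,
$$v'^{(k)}_\alpha\in\mathcal A_k(v)\ \text{ for all }\alpha,k\quad\Longrightarrow\quad\mathcal A_d(v')=\mathcal A_d(v)\ \text{ for all }d.\tag{16}$$

Put $J^0_A=r\hbar_r\partial_A\mathcal G$ and $u_\alpha^{(k)}=(\partial_{M(\alpha),1,0})^{k+1}J^0_{\alpha^*}$.

**Step 1: $w$ and $u$ are jet systems.** A term of $J_{r,\zeta,k}$ comes from a curve with $e$ connected components of genus $g_0$, where $e\mid r$. It carries $\hbar^{r+e(g_0-1)}$ and involves only the $\mathbf t_{r'}$ with $e\mid r'$. The exponent of $\hbar$ is $0$ if $e=r$ and $g_0=0$, and is at least $r/2$ otherwise.

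So $J_A\in\mathcal R$. Moreover, the $t$-dependent terms of $w_\alpha^{(k)}$ have weight $>r$, except for those linear in $\mathbf t_r$ that come from $F_0(\mathbf t_r,\mathbf t_{2r},\dots)$. To study these we may take $r=1$.

Let $m=\operatorname{ord}\zeta$. By (5), the coefficient of $t_{1,\eta,l}$ is an integral over genus-0 triples. They have two fixed marked points $x_1,x_2$, with eigenvalues $\zeta^{-1}$ and $\eta$, and $k+1$ further marked orbits of length $m$. The integrand is divisible by $\psi_{x_2}^l$.

On a component of this stack, let $E$ be the irreducible component of the generic curve that contains $x_2$. The automorphism fixes $x_2$ and the special point of $E$ leading to $x_1$. Every other special orbit of $E$ leads to at least one of the $k+1$ marked orbits, and different special orbits lead to different ones. So $E$, with its special points and its automorphism, has at most $k$ moduli. This forces $l\le k$.

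If $l=k$, there are exactly $k+1$ such special orbits, each leading to one marked orbit. Stability then forces $x_1\in E$. Hence $\eta=\zeta$ and $h$ has order $m$ on $E$. Each branch now carries a single marked point, so the curve equals $E$. By (15), the coefficient is a nonzero multiple of $\int_{\overline{\mathcal M}_{0,k+3}}\psi_1^k=1$.

The same argument applies to $u$, since the terms of $\mathcal G$ are indexed by admissible covers. Part 1 of the theorem follows.

**Step 2: $\partial_{A_0}\cdots\partial_{A_k}J^0_B\in\mathcal A_k(u)$ for $k\ge0$.** This derivative vanishes unless all its indices have the same value $M$ of $r\operatorname{ord}\zeta$. Fix $M$, put $H=M^2\hbar_M$, and let $U^{(l)}_j=H\partial_{T_0}^{l+2}\log\tau$, evaluated at $T^{M,j}$.

We use the KdV form of the Witten–Kontsevich theorem. It says that $H$ times any derivative of $\log\tau$ of order $k+2$ is a polynomial in $H$ and the $U^{(l)}$, and that its $H^g$-coefficient has differential degree $k+2g$.

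By (2) and Fourier inversion, $U_j^{(l)}$ is a $\mathbb C$-linear combination of the $\epsilon^{M-r}u^{(l)}_{r,\zeta}$. By (2) again, our derivative is a combination of the above polynomials multiplied by powers $\epsilon^N$ with $N\ge1-M$.

For $g\ge1$ we have $1-M+2Mg\ge2g$. So each resulting monomial $\epsilon^N\prod u^{(l_i)}_{\alpha_i}$ satisfies $\sum l_i\le k+\max(N,0)$. This bound persists when we rewrite the expression in terms of $\tilde u$. The function lies in $\mathcal R$, so after that rewriting only even $N\ge0$ survive. This proves the claim.

**Step 3: the deformation.** Define $\mathcal F(s)$ by $e^{\mathcal F(s)}=e^{s\Delta}e^{\mathcal G}$, and let $J_A(s)=r\hbar_r\partial_A\mathcal F(s)$. Differentiating in $s$ gives
$$\nabla J_B=\Delta J_B,\qquad\text{where}\quad\nabla=\partial_s-\sum_{C,D}P^{CD}J_C(s)\,\partial_D .$$
By induction on the power of $s$, no negative powers of $\hbar$ occur in $J_B(s)$. So $J_B(s)$ lies in the weight completion $\mathcal R_s$ of $\mathcal R[s]$, where $s$ has weight 0.

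Only finitely many $J_C$ have a term of any given weight. If $C$ has first index $r$, then $J_C$ has weight at least $r$. Its weight-$r$ part comes from $\mathcal B$ and is a constant multiple of $\hbar^{r/2}$.

Thus $\nabla$ is a continuous derivation of $\mathcal R_s$ that does not lower weight. Its weight-preserving part has coefficients in $\mathbb C[\hbar]$, and so is locally nilpotent. Therefore
$$\Phi(f)=(e^\nabla f)|_{s=0}$$
is a well-defined continuous homomorphism $\mathcal R_s\to\mathcal R$.

We have $\Phi(s)=1$, so $\Phi(f)=\Phi(f|_{s=1})$. Also $\Phi(\hbar)=\hbar$, and $\Phi(t_{r,\zeta,k})\equiv t_{r,\zeta,k}$ modulo $\mathbb C[\hbar]$ and terms of weight $>r$. Hence $\Phi$ restricts to an automorphism of $\mathcal R$ that takes jet systems to jet systems.

**Step 4: the degree bound is preserved.** Let $\mathcal C_d\subset\mathcal R_s$ be the closed $\mathbb C$-span of products of $\hbar$ and functions $\partial_{A_0}\cdots\partial_{A_k}J_B(s)$, $k\ge0$, of total degree at most $d$. Here such a function has degree $k$, and $\hbar$ has degree $-2$.

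Let $S=\{0,\dots,k\}$ and $\partial_S=\prod_{i\in S}\partial_{A_i}$. The Leibniz rule gives
$$\nabla\,\partial_SJ_B=\Delta\,\partial_SJ_B+\sum_{\emptyset\ne S'\subset S}\ \sum_{C,D}P^{CD}\,(\partial_{S'}J_C)\,(\partial_D\partial_{S\setminus S'}J_B).$$
Every term has degree at most $k$, because $\Delta$ carries at least one factor of $\hbar$. So $\nabla\mathcal C_d\subset\mathcal C_d$. By Step 2,
$$\Phi(\mathcal C_d|_{s=1})=\Phi(\mathcal C_d)\subset\mathcal A_d(u).$$

Since $\partial_{\nu_M}=\sum_{\zeta,k}\frac{(-c)^k}{k!}\partial_{M,\zeta,k}$, we have $w^{(k)}_\alpha\in\mathcal C_k|_{s=1}$. So (16) applies to the jet systems $\Phi(w)$ and $u$. It gives
$$\Phi(\mathcal A_d(w))=\mathcal A_d(\Phi(w))=\mathcal A_d(u).$$
Applying $\Phi^{-1}$, we obtain $\mathcal C_d|_{s=1}\subset\mathcal A_d(w)=\mathcal A_d$. In particular $\partial_AJ_B\in\mathcal A_0$ and $\partial_Aw_\alpha^{(k)}\in\mathcal A_{k+1}$, which proves part 2.

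By part 1 there are no relations among the jets. So the commuting derivations $\partial_A$ commute identically as flows on the jet variables. ∎

## 7. Proof of Theorem D

Write $x=t_0$ and $w=w_0+\hbar w_1+\cdots$. By [MT] (see also [M]), $w_0=e^v-1$, where
$$\partial_{t_k}v=\frac{v^k}{k!}v_x,\qquad v(x,0,0,\dots)=x .$$
Thus $\partial_{t_k}\partial_x^lv|_{t=0}=\delta_{k,l}$, and the jets of $w_0$ are independent.

Suppose that the equation exists. Then necessarily $Q_0=\log(1+w)\,w_x$, and the coefficient of $\hbar$ reads
$$\partial_{t_1}w_1=\partial_x(vw_1)+Q_1(w_0,\partial_xw_0,\dots).$$
Apply $\partial_{t_k}$ at $t=0$, with $k$ large. The term $Q_1$ drops out, and we obtain
$$\chi\big(\overline{\mathcal M}_{1,4},(L_1-1)^k(L_4-1)\big)=\chi\big(\overline{\mathcal M}_{1,3},(L_1-1)^k\big).\tag{17}$$

The class $L_4-1$ vanishes on the sections of $\overline{\mathcal M}_{1,4}\to\overline{\mathcal M}_{1,3}$, so on the left we may replace $L_1$ by its pull-back. The push-forward of $L_4-1$ is
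$$(\lambda+2)-(1-\lambda^{-1})=\lambda+\lambda^{-1}+1 .$$
So (17) says that $\chi\big(\overline{\mathcal M}_{1,3},(\lambda+\lambda^{-1})(L_1-1)^k\big)=0$.

The genus-one string equation [LQ] gives
$$\pi_*(L_1-1)^k=(1-\lambda^{-1})(L_1-1)^k+(L_1-1)^{k-1}.$$
Apply it twice, and use $\lambda=L$ on $\overline{\mathcal M}_{1,1}$. We get
$$\chi\big(\overline{\mathcal M}_{1,1},\ (L+L^{-1})(L-1+L^{-1})^2(L-1)^{k-2}\big)=0$$
for all large $k$. By the table in §4, the left side equals
$$-\tfrac38(k+8)(-2)^{k-2}+O(3^{k/2}),$$
where the main term comes from $\zeta=-1$. This is nonzero for large $k$, a contradiction.

Finally, a Miura transformation is invertible and involves finitely many derivatives at each order in $\hbar$. It would carry any linear combination of KdV flows to an equation of the excluded form. ∎
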